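\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm,geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sZ}{\mathsf{Z}}
\DeclareMathOperator{\Map}{Map}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{The homotopy classification of link maps\\ of codimension $\ge 2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A link map sends manifolds $P_1,\dots,P_r$ to a manifold $M$ with pairwise disjoint images. We reduce the existence of link maps, and their classification up to link concordance, to homotopy theory whenever all components have codimension at least $2$. The number of components, the fundamental groups and the dimension $\dim M\ge3$ are arbitrary, and no surgery obstruction appears. In particular, whether given maps can be pulled apart depends only on the homotopy type of $M$. For spheres in a sphere we obtain an analogue of Haefliger's exact sequence which remains valid in codimension $2$. The proofs combine a Stallings-type theorem with finger moves.
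\end{abstract}

\section{Introduction}

Let $M$ be a closed connected smooth manifold of dimension $m\ge3$, and let $P_1,\dots,P_r$ be closed connected smooth manifolds of dimensions $p_i\le m-2$. A \emph{link map} is a continuous map $f=\sqcup f_i\colon \sqcup P_i\to M$ whose components have pairwise disjoint images. A \emph{link concordance} is a link map $\sqcup P_i\times I\to M\times I$ taking $P_i\times t$ to $M\times t$ for $t=0,1$. Denote by
\[ LM(P_1,\dots,P_r;M) \]
the set of link concordance classes, and write $LM^m_{p_1,\dots,p_r}$ when all the manifolds are spheres. In that case link concordance is the same relation as \emph{link homotopy}, that is, homotopy through link maps \cite[Theorem~1.1.1]{BPT}.

For embedded links of spheres of codimension $>2$, Haefliger's exact sequence \cite{Hae} turns classification into homotopy theory. Crowley, Ferry and Skopenkov \cite{CFS} extracted from it the ranks of the groups of links. They name link maps among their motivations, and they close by asking what happens without the restriction on codimension. For embeddings, codimension $2$ brings in knot groups, and even concordance involves the obstruction groups of homology surgery \cite{CS}. This paper is about the corresponding question for link maps: \emph{is their classification a problem of homotopy theory, even in codimension $2$?}

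We show that it is. The main result identifies $LM(P_1,\dots,P_r;M)$ with a set defined in terms of homotopy types alone (Theorem~\ref{thm-main}). For spheres this leads to an exact sequence like Haefliger's (Theorem~\ref{thm-seq}).

\subsection{Background and a useful observation}\label{ssec-back}

In codimension $>2$, two-component link maps of spheres were classified for $2p_1+2p_2\le 3m-5$ by Habegger and Kaiser \cite{HK}; see also \cite{Sko}, and \cite{Kos90} for an exact sequence in a somewhat wider range. In codimension $2$ the principal classification theorems are those of Habegger and Lin \cite{HL}, for circles in $S^3$, and of Schneiderman and Teichner \cite{ST19}, for two $2$-spheres in $S^4$. In higher dimensions Kirk \cite{Kirk} constructed invariants, and embedded links of $n$-spheres in $S^{n+2}$, $n\ge2$, are known to be null-homotopic \cite{BT,BPT}. For general $M$ there are a first obstruction, complete in a stable range \cite{HQ,KW}, and a theory of Whitney towers in dimension $4$ \cite{ST14}.

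Milnor \cite{Mil} made the group of a link into a link homotopy invariant by forcing the meridians of each component to commute. We impose this relation on the homotopy type of the complement. The homotopy fibre that carries the meridians of a component is replaced by an infinite loop space.

Fix integers $q_1,\dots,q_r\ge1$; for a link map $q_i=m-p_i-1$. Given a map $f\colon P\to X$ and a stable spherical fibration $\nu$ over $P$, let $E(f)$ be the parametrized spectrum over $X$ whose fibre at $x$ is the Thom spectrum of $\nu$ over the homotopy fibre of $f$ at $x$.

\begin{definition*}
A \emph{system} $\cS$ consists of the following data, for $i=1,\dots,r$:
\begin{itemize}
\item spaces and maps $Z\to X_i\xleftarrow{f_i}P_i$, where the spaces $P_i$ are called the \emph{sources};
\item a stable spherical fibration $\nu_i$ over $P_i$ with fibre $S^{q_i+1}$;
\item a section $\tau_i$ of $\Omega^\infty E(f_i)$ over $X_i$, trivialized over $Z$, called the \emph{Thom class}.
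\end{itemize}
The \emph{total space} $W$ is the homotopy pushout of all the $X_i$ along $Z$. Let $Z(\tau_i)$ be the space of pairs consisting of a point $x\in X_i$ and a path from $\tau_i(x)$ to $0$. The trivialization is a map $Z\to Z(\tau_i)$. The system is \emph{saturated} if this map is an equivalence for every $i$.
\end{definition*}

A link map $f$ has a system $\cS(f)$ with total space $M$. Here $Z$ is the complement of small neighbourhoods of all the components, $X_i$ is obtained by putting back the $i$-th neighbourhood, $\nu_i=f_i^*TM-TP_i$, and $\tau_i$ is Poincar\'e dual to $f_i$. Details are in Section~\ref{ssec-geom}.

Every system can be saturated. Let $R_j\cS$ be obtained by replacing $Z$ with $Z(\tau_j)$ and, for $i\ne j$, replacing $X_i$ with $X_i\cup_Z Z(\tau_j)$. The \emph{saturation} $L\cS$ is the colimit of
\begin{equation}\label{eq-L}
\cS\to R_1\cS\to R_2R_1\cS\to\dots\to R_r\cdots R_1\cS\to R_1R_r\cdots R_1\cS\to\dots
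\end{equation}
It has the same sources and total space as $\cS$. Everything in the paper rests on the following rigidity property.

\begin{lemma}\label{lem-rigid}
Let $\cS\to\cS'$ be a morphism of saturated systems which is an equivalence on their total spaces, assumed connected. Let $l\ge1$. If the maps $P_i\to P_i'$ are $(l-1)$-connected, then $Z\to Z'$ and $X_i\to X_i'$ are $l$-connected.
\end{lemma}

In particular, the morphism is an equivalence if it is an equivalence on the sources.

\subsection{The classification theorem}

Consider a system with sources $P_i$ and an equivalence $W\simeq M$, and let $g_i\colon P_i\to M$ be the resulting \emph{underlying maps}. Extend $\tau_i$ by zero to a section of $\Omega^\infty E(g_i)$ over $M$. Poincar\'e duality, the Hurewicz map and the Thom isomorphism turn it into a class in $H_{p_i}(P_i)$, with coefficients twisted by the orientation character of $\nu_i-g_i^*TM$. We call the system a \emph{formal link map} if this is a fundamental class of $P_i$ for every $i$. The spaces $Z$ and $X_i$ are not required to be finite or to satisfy any duality.

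Two formal link maps are \emph{equivalent} if there is an equivalence of systems which respects, up to homotopy, the identifications of the sources with $P_i$ and of the total spaces with $M$.

\begin{theorem}\label{thm-main}
Assume that $m\ge3$ and $p_1,\dots,p_r\le m-2$. Then $f\mapsto L\cS(f)$ is a bijection from $LM(P_1,\dots,P_r;M)$ to the set of equivalence classes of saturated formal link maps. In particular, maps $g_i\colon P_i\to M$ are homotopic to maps with pairwise disjoint images if and only if they underlie a formal link map.
\end{theorem}

\begin{corollary}\label{cor-inv}
Under the same assumptions, a homotopy equivalence $h\colon M\to M'$ of closed manifolds induces a bijection $LM(P_1,\dots,P_r;M)\cong LM(P_1,\dots,P_r;M')$. Maps $g_i\colon P_i\to M$ can be pulled apart if and only if the maps $hg_i$ can.
\end{corollary}

For instance, whether a collection of surfaces in a closed smooth $4$-manifold can be pulled apart depends only on the homotopy type of the $4$-manifold.

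\subsection{The Haefliger sequence for link maps}\label{ssec-seq}

Let $\cU$ be the saturation of the system $*$ in which all the spaces are points and the $\nu_i$ are trivial. Denote its spaces by $\sZ\to\sX_i$. They depend only on $q_1,\dots,q_r$. Their homotopy pushout is contractible, and there are fibration sequences
\begin{equation}\label{eq-fib}
Q\bigl(S^{q_i}\wedge(\Omega\sX_i)_+\bigr)\to\sZ\to\sX_i, \qquad\text{where } Q=\Omega^\infty\Sigma^\infty.
\end{equation}
For $g\ge2$ let $w_i$ be the composite of stabilization with the inclusion of the fibre:
\[
w_i\colon \pi_g(\sX_i)=\pi_{g-1}(\Omega\sX_i)\to\pi^S_{g-1}\bigl((\Omega\sX_i)_+\bigr)\to\pi_{g-1+q_i}(\sZ).
\]
Put $w=w_1+\dots+w_r$. In Haefliger's theory the role of $\sZ$ is played by the wedge of the meridian spheres, and that of $w_i$ by the Whitehead product with the $i$-th meridian.

In codimension $2$ the connected sum of link maps is in general not well defined, so we use string link maps, as in \cite{HL}. Fix disjoint standard discs $e_i\colon D^{p_i-1}\to D^{m-1}$. A \emph{string link map} is a link map $\sqcup D^{p_i-1}\times I\to D^{m-1}\times I$ equal to $\sqcup e_i\times\mathrm{id}$ on the boundary. Their concordance classes relative to the boundary form a monoid $SL^m_{p_1,\dots,p_r}$ under stacking. The \emph{closure} of a string link map is its union with the trivial one, a link map of spheres in $S^m$.

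\begin{theorem}\label{thm-seq}
Assume that $2\le p_1,\dots,p_r\le m-2$.

\noindent\textup{(a)} The monoid $SL^m_{p_1,\dots,p_r}$ is a group, and there is an exact sequence
\[
\bigoplus_i\pi_{p_i+1}(\sX_i)\xrightarrow{w}\pi_{m-1}(\sZ)\to SL^m_{p_1,\dots,p_r}\oplus\bigoplus_i\pi^S_{p_i}\to\bigoplus_i\pi_{p_i}(\sX_i)\xrightarrow{w}\pi_{m-2}(\sZ).
\]
\noindent\textup{(b)} Closure maps $SL^m_{p_1,\dots,p_r}$ onto $LM^m_{p_1,\dots,p_r}$, and only the trivial element has a null-homotopic closure. If $r=2$, or if all $p_i\le m-3$, then closure is an isomorphism.
\end{theorem}

The summands $\pi^S_{p_i}$ record stable framings of the components.

\subsection{The organization of the paper and its relationship to other work}

Sections~\ref{ssec-sat} and~\ref{ssec-rigid} contain the homotopy theory. Section~\ref{ssec-geom} states a relative realization theorem, which is proved in Sections~\ref{ssec-sources} and~\ref{ssec-real}. The results above are deduced from it in Sections~\ref{ssec-main} and~\ref{ssec-seq-proof}. Section~\ref{sec-further} gives two geometric criteria and some open problems.

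Several ingredients have earlier sources. Theorem~\ref{thm-main} is modelled on the Browder--Casson--Sullivan--Wall theorem on Poincar\'e embeddings \cite[\S11]{Wall}, which needs codimension $>2$. Mapping the complement of a disc link to a universal localized space is the method of Le Dimet \cite{LD}, and Lemma~\ref{lem-rigid} is in the spirit of Stallings' theorem \cite{Sta}. Treating intersections as sections of parametrized spectra, and desuspending such sections, follows Klein and Williams \cite{KW}. The last step in even dimensions is a form of the contraction and push-off used by Teichner \cite{Tei}, with Casson's finger moves; see also \cite{BT}.

\section{Proofs}

All fibres, fibre products and colimits are homotopy ones. A map is $k$-connected if its fibres are $(k-1)$-connected. We write $\Gamma(X,Z;E)$ for the space of sections of $\Omega^\infty E$ over $X$ trivialized over $Z$.

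\subsection{Saturation}\label{ssec-sat}

A \emph{morphism} $\phi\colon\cS\to\cS'$ consists of a map of diagrams, equivalences $\nu_i\simeq\phi^*\nu'_i$, and paths joining the images of $\tau_i$ and $\tau'_i$ in $\Gamma(X_i,Z;\phi^*E(f'_i))$. Systems form an $\infty$-category. Colimits are formed on the underlying diagrams, and a morphism which is an equivalence on all the spaces is invertible. There is a \emph{framed} variant, in which the $\nu_i$ are trivialized and morphisms respect the trivializations. Sections~\ref{ssec-sat}--\ref{ssec-real} apply to both variants.

A morphism is \emph{$k$-connected} if it is $k$-connected on $Z$, on all $X_i$ and on all $P_i$. It is \emph{elementary of type $j$} if it is an equivalence on $X_j$ and on all the sources, and $X'_i\simeq X_i\cup_ZZ'$ for $i\ne j$. Any factorization $Z\to Z'\to Z(\tau_j)$ defines such a morphism. For $i\ne j$ the new Thom class is obtained by pushing the coefficients forward and using the excision equivalence $\Gamma(X'_i,Z';E)\simeq\Gamma(X_i,Z;E)$. The case $Z'=Z(\tau_j)$ gives $\cS\to R_j\cS$. Elementary morphisms do not change the total space.

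We shall often use the following observation. The fibre of $Z(\tau_i)\to X_i$ at $x$ is connected. After a choice of base point it becomes $\Omega^\infty B_x$, where $B_x=\Sigma^{-1}E(f_i)_x$ has cells in dimensions $\ge q_i\ge1$. If a morphism is $k$-connected on $X_i$ and on $P_i$, then it is $(k-1)$-connected on the fibres of $f_i$. Hence
\begin{equation}\label{eq-conn}
B_x\to B'_{\phi(x)}\quad\text{is $k$-connected.}
\end{equation}

\begin{lemma}\label{lem-sat}
\textup{(a)} If $\cS\to\cS'$ is elementary and $\cV$ is saturated, then $\Map(\cS',\cV)\to\Map(\cS,\cV)$ is an equivalence.

\noindent\textup{(b)} The functor $R_j$ preserves sequential colimits and $k$-connected morphisms.

\noindent\textup{(c)} The system $L\cS$ is saturated, and $\Map(L\cS,\cV)\simeq\Map(\cS,\cV)$ for saturated $\cV$.
\end{lemma}

\begin{proof}
(a) Let the type be $j$ and fix a morphism $\cS\to\cV$. By saturation, a lift of $Z'\to X_j\to X_j^\cV$ to $Z^\cV$ is the same as a trivialization over $Z'$ of the pulled back Thom class. To extend the morphism one must choose such a trivialization, extending the given one over $Z$, and identify it with the trivialization transported from $\tau'_j$ along the given path. These choices form a contractible space. For $i\ne j$ the map on $X'_i$ is then forced by the pushout property, and the path by excision.

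(b) Finite limits, Thom spectra and $\Omega^\infty$ commute with sequential colimits, hence so does $Z(\tau_j)$. By~\eqref{eq-conn}, a $k$-connected morphism is $k$-connected on $Z(\tau_j)$. It is then $k$-connected on the pushouts $X_i\cup_ZZ(\tau_j)$.

(c) For each $j$, the map $Z\to Z(\tau_j)$ is an equivalence for infinitely many terms of~\eqref{eq-L}, hence for the colimit. The second assertion follows from (a).
\end{proof}

\subsection{Rigidity}\label{ssec-rigid}

In this subsection we prove Lemma~\ref{lem-rigid}. We first prove a homological version and then pass to homotopy groups by a nilpotence argument.

\begin{claim}\label{cla-hom}
Let a morphism of saturated systems be $(s-1)$-connected on $X_i$ and $P_i$, where $s\ge1$. For any local system $\Lambda$ on $X'_i$, the map $H_t(X_i,Z;\Lambda)\to H_t(X'_i,Z';\Lambda)$ is bijective for $t\le s$ and surjective for $t=s+1$.
\end{claim}

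\begin{proof}
Omit the index $i$. Let $T$ be the parametrized spectrum over $X$ formed by the unreduced suspensions of the fibres of $Z\to X$. Then $H_*(X,Z;\Lambda)=H_*(X;T\wedge H\Lambda)$. The Thom class gives a natural map $T\to E(f)$. Let $D$ be its fibre. It suffices to prove the assertion with $E(f)$ and with $D$ in place of $T$.

By the Thom isomorphism, $H_t(X;E(f)\wedge H\Lambda)$ is a twisted homology group $H_{t-q-1}(P)$. Since $P\to P'$ is $(s-1)$-connected and $q\ge1$, the assertion holds for $E(f)$.

By saturation, $D_x$ is the suspension of the fibre of the counit $\Sigma^\infty\Omega^\infty B_x\to B_x$. Since $B_x$ is $0$-connected, this fibre has a natural convergent tower with layers $(B_x^{\wedge j})_{h\Sigma_j}$, $j\ge2$ \cite{AK}. So $D$ and $D'$ are fibrewise $2$-connected. The map $B_x\to B'_{\phi(x)}$ is $(s-1)$-connected by~\eqref{eq-conn}, so it is $s$-connected on the layers, and $D\to\phi^*D'$ is $(s+1)$-connected. Finally, the change of base from $(X,\phi^*D')$ to $(X',D')$ is $(s+2)$-connected in homology. This proves the assertion for $D$.
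\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem-rigid}]
Let $F_i$ be the fibre of $Z\to X_i$. It is a connected infinite loop space, and $F_i\to F'_i$ is an infinite loop map. So all of $Z,X_i,Z',X'_i$ are connected. The kernel $N_i$ of $\pi_1Z\to\pi_1X_i$ is the image of $\pi_1F_i$, and is therefore abelian. The kernel of $\pi_1Z\to\pi_1W$ is $N=N_1\cdots N_r$. By Fitting's theorem, a product of finitely many nilpotent normal subgroups is nilpotent. Thus $N$ is nilpotent, and so is the corresponding group $N'$.

Let $1\le s\le l$ and suppose that $Z\to Z'$ and all $X_i\to X'_i$ are $(s-1)$-connected. We show that they are $s$-connected. Put $\Lambda=\Z[\pi_1W]$. We have $H_*(W,Z;\Lambda)=\bigoplus_iH_*(X_i,Z;\Lambda)$ and $W\simeq W'$. So Claim~\ref{cla-hom} and the five lemma give
\begin{equation}\label{eq-van}
H_s(Z',Z;\Lambda)=0.
\end{equation}

If $s=1$, this says that $N\to N'$ is onto after abelianization. It is therefore onto, because $N'$ is nilpotent. Hence $\pi_1Z\to\pi_1Z'$ and $\pi_1X_i\to\pi_1X'_i$ are onto.

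Let $s\ge2$ and put $\Pi=\pi_s(Z',Z)$. By the relative Hurewicz theorem, \eqref{eq-van} says that $\Pi=[N,\Pi]$ in the semidirect product $\Pi\rtimes N$. Consider the exact sequence
\[
\pi_s(F'_i,F_i)\to\Pi\to\pi_s(X'_i,X_i)\to\pi_{s-1}(F'_i,F_i).
\]
The last term is trivial by~\eqref{eq-conn}. Let $\Pi_i\subset\Pi$ be the image of the first term. The group $N_i$ acts trivially on $\pi_s(X'_i,X_i)$, so $[N_i,\Pi]\subset\Pi_i$. Since $F_i\to F'_i$ is an infinite loop map, $\Pi_i$ is abelian and $N_i$ acts trivially on it. Hence $\Pi_iN_i$ is an abelian normal subgroup of $\Pi\rtimes N$.

The product of these subgroups is normal and contains $N$, so it contains $[N,\Pi]=\Pi$. By Fitting's theorem $\Pi\rtimes N$ is nilpotent. Now $\Pi=[N,\Pi]$ forces $\Pi$ to be trivial, and then so is its quotient $\pi_s(X'_i,X_i)$.
\end{proof}

\subsection{Systems carried by a manifold}\label{ssec-geom}

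We use Poincar\'e--Atiyah duality in the following form; see \cite{MS,KW}. Let $A$ be a compact manifold with $\partial A=\partial_0A\cup\partial_1A$, and let $E$ be a parametrized spectrum over $A$. Then $\Gamma(A,\partial_0A;E)$ is $\Omega^\infty$ of the homology spectrum of $(A,\partial_1A)$ with coefficients in $E\wedge S^{-TA}$. This equivalence is natural in $E$. It takes restriction to $\partial_1A$ to the boundary map, and extension by zero to push-forward.

From here to the end of Section~\ref{ssec-real}, $M$ is a compact $n$-manifold, possibly with boundary. A \emph{decomposition} of $M$ is a family of disjoint compact submanifolds $A_1,\dots,A_r$ of codimension $0$ whose frontiers are neatly embedded hypersurfaces. Let $C$ be the closure of their complement and put $X_i=C\cup A_i$. A system is \emph{decomposed} if it has the form $C\to X_i\leftarrow K_i$ with finite complexes $K_i$.

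By excision and duality, a Thom class for such a diagram is the same as a \emph{cycle} in $A_i\times_{X_i}K_i$. By this we mean a point in $\Omega^\infty$ of the Thom spectrum of $\nu_i-TM$ over this space, relative to the part lying over $\partial M$. Every cycle is carried by a finite complex.

Now let $P_i$ be compact manifolds of dimensions $n-q_i-1$, and let $f_i\colon(P_i,\partial P_i)\to(A_i,A_i\cap\partial M)$ be maps. Then $P_i$ lifts to $A_i\times_{X_i}P_i$, so a cycle on $(P_i,\partial P_i)$ determines a Thom class. By duality on $P_i$, such a cycle is a section $u_i$ of the parametrized $0$-sphere spectrum
\[ \xi_i=\nu_i+TP_i-f_i^*TM. \]
We call $u_i$ a \emph{unit} if it generates every fibre, that is, trivializes $\xi_i$. If all the $u_i$ are units we call the system \emph{geometric}. It receives a morphism from its \emph{boundary}, a geometric system in $\partial M$.

The system $\cS(f)$ of a link map is the case $\nu_i=f_i^*TM-TP_i$, $u_i=1$, for some choice of the $A_i$. In the unframed variant every geometric system is equivalent to one of this form.

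\begin{theorem}\label{thm-fill}
Let $M$ and $P_i$ be compact connected manifolds of dimensions $n\ge3$ and $n-q_i-1$. Let $\cV$ be a saturated system with sources $P_i$ and total space $M$. Let $\cS_\partial$ be a geometric system of a link map $\sqcup\partial P_i\to\partial M$, and let $\sigma\colon\cS_\partial\to\cV$ be a morphism inducing the inclusions on sources and total spaces. Assume that either all $\partial P_i$ are nonempty, or all the manifolds are closed and $\cV$ is a formal link map.

Then $\cS_\partial$ is the boundary of a geometric system $\cS$ of a link map $\sqcup P_i\to M$, and $\sigma$ extends to a morphism $\cS\to\cV$ inducing the identity on sources and total spaces.
\end{theorem}

The proof occupies the next two subsections. Put $k=\lfloor n/2\rfloor$ and write $Z'\to X'_i\leftarrow P_i$ for the diagram of $\cV$. In the proof, all systems and morphisms lie under $\cS_\partial$ and over $\cV$, compatibly with $\sigma$. All systems have total space $M$, and the decomposed ones have boundary $\cS_\partial$. By Lemma~\ref{lem-sat}(a), the target of an elementary morphism lies over $\cV$, in an essentially unique way, as soon as its domain does. We triangulate $M$ and use piecewise linear general position and regular neighbourhoods.

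\subsection{Making the sources highly connected}\label{ssec-sources}

Call a decomposed system \emph{prepared} if, for every $i$, its source $K_i$ is obtained from a finite complex $V_i\supset\partial P_i$ by attaching cells of dimension $\le k$, the complex $V_i$ maps into $A_i$, and the Thom class is dual to a cycle on $(V_i,\partial P_i)$. The attached cells only map into $X_i$, so cells of different sources may meet.

\begin{claim}\label{cla-prep}
A prepared system exists. Every decomposed system receives a $k$-connected morphism from a prepared one.
\end{claim}

\begin{proof}
Write the total space of $\cV$ as the union of the mapping cylinders of $Z'\to X'_i$. The equivalence from $M$ to this space extends the map given by $\sigma$ on $\partial M$. Make it transverse to the middle levels of the cylinders, relative to $\partial M$. This gives a decomposition and a map of diagrams. The pulled back Thom classes are cycles in $A_i\times_{X'_i}P_i$, whose boundaries are identified by $\sigma$ with the given cycles on $\partial P_i$. They are carried by finite complexes $V_i\supset\partial P_i$. Take $K_i=V_i$.

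Given a decomposed system, choose finite complexes $V_i\to A_i\times_{X_i}K_i$ containing $\partial P_i$ and carrying its cycles. As the new source take the union of $V_i$ with the $k$-skeleton of the mapping cylinder of $V_i\to K_i$.
\end{proof}

The next construction changes the decomposition while keeping one $X_j$ fixed. Let $\cS$ be prepared. Let $\Sigma\subset\partial X_j$ be the union of $C\cap\partial M$ and the frontiers of the $A_i$ with $i\ne j$. Let $J_0$ be the part in $C$ of the images of the attached cells of the $K_i$ with $i\ne j$. We may take it to be a polyhedron of dimension $\le k$.

Suppose we are given a compact polyhedron $J$ of dimension $\le k$ with $J_0\subset J\subset X_j$, and a lift $\Sigma\cup J\to Z(\tau_j)$ extending the given one on $\Sigma\cup J_0$. Replace $C$ by a regular neighbourhood of $\Sigma\cup J$, and $A_j$ by the closure of its complement in $X_j$. For $i\ne j$ the source $K_i$ still maps into the new $X_i$, and we keep the cycle on $V_i$. This defines a decomposed system $\cS[J]$. There are elementary morphisms of type $j$
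\[
\cS\leftarrow\cS[J_0]\to\cS[J]\to R_j\cS.
\]

\begin{claim}\label{cla-approx}
There is a sequence $\cS[J_0]\to\cS[J_1]\to\dots$ whose colimit maps to $R_j\cS$ by a $k$-connected morphism.
\end{claim}

\begin{proof}
Take a map $(D^l,S^{l-1})\to(Z(\tau_j),\Sigma\cup J_t)$ with $l\le k$. Project it to $X_j$ and put it in general position, with its interior in the interior of $X_j$. As $2k\le n$, the new cell meets itself and $J_t$ in at most finitely many further points. Let $J_{t+1}$ be the union of $J_t$ with its image. Up to homotopy, $\Sigma\cup J_{t+1}$ is obtained from $\Sigma\cup J_t$ by attaching the cell and some arcs. The lift to $Z(\tau_j)$ extends over these arcs, because $Z(\tau_j)\to X_j$ has connected fibres. So any given relative homotopy class of dimension $\le k$ can be killed.

The homotopy groups of $Z(\tau_j)$ are countable, since $X_j$ and $K_j$ are finite. We can therefore arrange that every such class, at every stage, is killed later. Then $\Sigma\cup\bigcup_tJ_t\to Z(\tau_j)$ is $k$-connected. The maps on the $X_i$ with $i\ne j$ are pushouts of this map, and the other spaces do not change.
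\end{proof}

\begin{claim}\label{cla-conn}
There is a prepared system for which all the maps $K_i\to P_i$ are $k$-connected.
\end{claim}

\begin{proof}
For any prepared system the $K_i$ are nonempty, so these maps are $0$-connected. Suppose that they are $(l-1)$-connected for $\cS$, where $l\le k$.

Say that a system with finite sources $K_i$ is \emph{$l$-good} if, for every $i$, the map $K_i\to X_i\times_{X'_i}P_i$ extends over finitely many cells of dimension $\le l$ so that the resulting complex maps $l$-connectedly to $P_i$. It suffices to find an $l$-good prepared system, since we can then add these cells to its sources. We need two facts.
\begin{enumerate}
\item[(i)] If a sequential colimit of systems with fixed sources is $l$-good, then so is some term. This is compactness.
\item[(ii)] If $\bar\cT\to\cT$ is $k$-connected, both systems have finite sources, and $\cT$ is $l$-good, then so is $\bar\cT$. Indeed, let $K_i^+$ be the enlarged source for $\cT$. Attach to $\bar K_i$ the $l$-skeleton of the mapping cylinder of $\bar K_i\to K_i^+$. These cells lift from $X_i$ to $\bar X_i$.
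\end{enumerate}

By Lemma~\ref{lem-rigid}, the morphism $L\cS\to\cV$ is $l$-connected on the spaces $X_i$. So the $l$-skeleton of the mapping cylinder of $K_i\to P_i$ lifts, relative to $K_i$, and $L\cS$ is $l$-good. By (i), some $R_{j_N}\cdots R_{j_1}\cS$ is $l$-good.

If $N>0$, put $R=R_{j_N}\cdots R_{j_2}$ and apply Claim~\ref{cla-approx} with $j=j_1$. By Lemma~\ref{lem-sat}(b), the colimit of the $R\cS[J_t]$ maps $k$-connectedly to $RR_{j_1}\cS$. By (ii) and (i), some $R\cS[J_t]$ is $l$-good. Claim~\ref{cla-prep} gives a $k$-connected morphism $\bar\cS\to\cS[J_t]$ with $\bar\cS$ prepared. By Lemma~\ref{lem-sat}(b) and (ii), $R\bar\cS$ is $l$-good. We have decreased $N$, and after finitely many steps we reach an $l$-good prepared system.
\end{proof}

\subsection{Realizing the components}\label{ssec-real}

Theorem~\ref{thm-fill} follows from Claim~\ref{cla-conn} by applying the next claim for $j=1,\dots,r$ in turn.

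\begin{claim}\label{cla-real}
Let $\cS$ be prepared, with all $K_i\to P_i$ being $k$-connected, and fix $j$. There is another such system in which $V_j=K_j=P_j$ and the $j$-th cycle is a unit, while $A_i$, $K_i$, the map $V_i\to A_i$ and the cycle are unchanged for $i\ne j$.
\end{claim}

\begin{proof}
Put $J=J_0$ and replace $\cS$ by $\cS[J]$. Its $j$-th piece $A$ is a deformation retract of $X_j-(\Sigma\cup J)$. By general position $A\to X_j$ is $(n-k-1)$-connected. Write $P=P_j$ and $F=A\times_{X_j}K_j$. Since $n-k-1\le k$, the fibre $\Phi$ of $F\to P$ is $(n-k-2)$-connected.

By duality on $P$, the $j$-th cycle is a section over $P$ of the bundle with fibre $\Omega^\infty(\Sigma^\infty\Phi_+\wedge\xi_j)$. Its image $u$ in $\xi_j$ is a unit. If $\partial P\ne\emptyset$, this is because $u$ is a unit on $\partial P$ and $P$ is connected. In the closed case it is the definition of a formal link map.

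Use $u$ to trivialize $\xi_j$. The cycle becomes a section $\omega$ of the bundle whose fibre is the fibre of $Q(\Phi_+)\to QS^0$ over $1$. This space contains $\Phi$, and it is $Q\Phi$ once a base point of $\Phi$ is chosen. Over $\partial P$ the section $\omega$ lies in $F$. It is enough to deform $\omega$, relative to $\partial P$, to a section of $F$. Such a section gives a map $P\to A$, together with a morphism to $\cS[J]$ from the system with $j$-th source $P$ and cycle $u$.

By Freudenthal's theorem $\Phi\to Q\Phi$ is $(2n-2k-3)$-connected. This gives the required deformation unless
\[ n=2k\quad\text{and}\quad\dim P=2k-2. \]
In that case $k\ge2$, and we can deform $\omega$ into $F$ away from the top cells of $P$. We remove the remaining obstruction in three steps.

\emph{Step 1: the obstruction.} On each top cell, $\omega$ gives an element of $\pi_{2k-2}(Q\Phi,\Phi)$. This group is a quotient of $\pi_{2k-2}(\Omega\Sigma\Phi,\Phi)$, which is the tensor square of $\pi_{k-1}\Phi$. For $k\ge3$ this is the Blakers--Massey theorem. For $k=2$ it holds with the nonabelian tensor square \cite{BL}. The image $\{a,b\}$ of $a\otimes b$ is the top cell of the map $a+b\colon S^{k-1}\times S^{k-1}\to Q\Phi$.

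Since $K_j\to P$ is $k$-connected, $\pi_{k-1}\Phi$ is a quotient of $\pi_{k-1}$ of the fibre of $A\to X_j$. By general position it is generated by \emph{meridians}. These are boundaries of small normal discs to the $k$-simplices of $J$, joined to the base point by paths in $A$. The set of meridians is closed under inversion and under the action of $\pi_1$. By the defining relations of the tensor square, the classes $\{a,b\}$ with $a,b$ meridians are therefore generators.

So we may assume that $\omega$ lies in $F$ outside finitely many small discs of $P$, and equals such a class $\{a,b\}$ on each of them. For each disc, the two paths form an arc joining two points of $J$. We may take these arcs to be disjoint and embedded. A regular neighbourhood of an arc is a ball $B$ which meets $J$ in two parallel $k$-discs and lifts to $K_j$, and $a\vee b$ is the resulting map
\[ S^{k-1}\vee S^{k-1}\simeq B-J\to\Phi. \]
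The cycle is now carried by a complex $V$ of dimension $n-2$. It is obtained from $P$ by removing the small discs and attaching their boundaries to these wedges.

\emph{Step 2: finger moves.} Perturb each arc so that it misses the image of $V$, which is possible because $\dim V=n-2$. Push one of the two $k$-discs along the arc and through the other. This is a homotopy of $J$, in the complement of $V$, onto a polyhedron $J'$ with two new double points in each ball. The cycle on $V$ defines a Thom class for the decomposition given by $\Sigma\cup J'$, and we obtain an elementary morphism of type $j$ from $\cS[J]$ to the new system. The sources $K_i$, $i\ne j$, are carried along.

Near one double point in $B$ choose coordinates $(x,y)\in\R^k\times\R^k$ in which the two sheets are the coordinate planes, and let $T=\{|x|=|y|=\varepsilon\}$. In $B-J'$ the map $a\vee b$ is homotopic to the inclusion of the wedge in the torus $T$, for suitable orientations. So each small disc of $P$ can be mapped to the top cell of the corresponding torus. This gives a section $s$ of the new bundle $F$.

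On each disc, the difference between $\omega$ and $s$ is a class in $\pi^S_{2k-2}(T)$. It has degree $\pm1$ and is killed by both projections $T\to S^{k-1}$. It is therefore $\pm[T]$, where $T$ has its standard framing. Thus the cycle equals $[s]+\sum\pm[T]$.

\emph{Step 3: discarding the tori.} We claim that the Thom class of $[T]$ vanishes in $\Gamma(X_j,\Sigma\cup J;E)$, where $E=E(K_j\to X_j)$ and $J$ maps onto $J'$ by the finger move. Let $B_0$ be a small ball around the double point which contains $T$. Let $Y$ be obtained from $\partial B_0$ by attaching the two sheets as \emph{disjoint} $k$-cells. By excision, the class is induced by the map
\[
(B_0,Y)\to(\R^2,\R^2-0),\qquad(x,y)\mapsto(|x|^2-\varepsilon^2,\ |y|^2-\varepsilon^2).
\]
The space $Y$ is simply connected, since $k\ge2$. So this map of pairs is null-homotopic, which proves the claim.

Consequently $\cS[J]$ also has an elementary morphism to the system with decomposition given by $\Sigma\cup J'$ and with cycle $[s]$. By Lemma~\ref{lem-sat}(a) that system lies over $\cV$. Its cycle is given by a section of $F$, as required.
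\end{proof}

\subsection{The classification}\label{ssec-main}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
We use unframed systems. The system $\cS(f)$ is a formal link map, and hence so is $L\cS(f)$.

\emph{The map is well defined.} Let $G$ be a link concordance from $f$ to $f'$. We may assume that it is a product near the ends. Any decompositions chosen for $f$ and $f'$ then extend to one for $G$. The morphisms $\cS(f)\to\cS(G)\leftarrow\cS(f')$ are equivalences on sources and total spaces. By Lemma~\ref{lem-rigid} they become equivalences after saturation.

\emph{Surjectivity.} Let $\cV$ be a saturated formal link map. The closed case of Theorem~\ref{thm-fill} gives a link map $f$ and a morphism $\cS(f)\to\cV$. It extends to $L\cS(f)$ by Lemma~\ref{lem-sat}(c), and the extension is an equivalence by Lemma~\ref{lem-rigid}.

\emph{Injectivity.} Suppose that $L\cS(f)$ and $L\cS(f')$ are equivalent to $\cV$. We obtain a morphism $\cS(f)\sqcup\cS(f')\to\cV$. The homotopies in the definition of equivalence identify the sources and total space of $\cV$ with $P_i\times I$ and $M\times I$, relative to the ends. Theorem~\ref{thm-fill} for $M\times I$ gives a link concordance.

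The last assertion follows from surjectivity, because saturation does not change the underlying maps.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-inv}]
The definition of a formal link map uses only Poincar\'e duality in $M$. Composing the identification $W\simeq M$ with $h$ is thus a bijection on equivalence classes of saturated formal link maps. It replaces the underlying maps $g_i$ by $hg_i$.
\end{proof}

\subsection{The exact sequence}\label{ssec-seq-proof}

In this subsection all systems are framed and \emph{pointed}, that is, equipped with a morphism from $*$. We write $\Map_*$ for spaces of pointed morphisms. To point a geometric system we choose a point of $C$, a point of each $P_i$, and a path between them in $X_i$. Call a system \emph{acyclic} if its sources and total space are contractible.

\begin{lemma}\label{lem-term}
If $\cS$ is acyclic, then $\Map_*(\cS,\cU)$ is contractible.
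\end{lemma}

\begin{proof}
By Lemma~\ref{lem-rigid}, the morphism $L(*)\to L\cS$ is an equivalence. So Lemma~\ref{lem-sat}(c) gives $\Map_*(\cS,\cU)\simeq\Map_*(*,\cU)$.
\end{proof}

Let $\cD$ be the geometric system of the standard discs $e_i$ in $D^{m-1}$, with tubular neighbourhoods and $u_i=1$. Its boundary $\cT$ is the system of a trivial link $\sqcup S^{p_i-2}\subset S^{m-2}$. Choose base points and paths in $S^{m-2}$ in the standard way, and put
\[ \cN=\Map_*(\cT,\cU). \]
By Lemma~\ref{lem-term}, the unique morphism $\cD\to\cU$ gives a base point of $\cN$.

\begin{claim}\label{cla-pi1}
There is an isomorphism $SL^m_{p_1,\dots,p_r}\oplus\bigoplus_i\pi^S_{p_i}\cong\pi_1\cN$.
\end{claim}

\begin{proof}
The standard system on $\partial(D^{m-1}\times I)$ is $\cS_\partial=\cD\cup_\cT\cD$. Hence $\Map_*(\cS_\partial,\cU)\simeq\Omega\cN$.

Take a string link map $f$, a decomposition for it which is standard on the boundary, and units $u_i$ equal to $1$ on the boundary. Up to homotopy, $u_i$ is an element of $\pi_{p_i}(QS^0,1)=\pi^S_{p_i}$. The resulting geometric system is acyclic. Let $\Theta(f,u)\in\pi_1\cN$ be the restriction to $\cS_\partial$ of its unique morphism to $\cU$.

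By uniqueness, stacking corresponds to composition of loops. A concordance together with a homotopy of the units gives an acyclic system through which both morphisms factor. So $\Theta$ is a well-defined homomorphism of monoids.

Theorem~\ref{thm-fill}, applied to $D^m$ and $\cV=\cU$, shows that $\Theta$ is onto. If $\Theta(f,u)=\Theta(f',u')$, the two morphisms to $\cU$ glue to a morphism from the system on $\partial(D^m\times I)$. Theorem~\ref{thm-fill} for $D^m\times I$ then gives a concordance from $f$ to $f'$ and a homotopy from $u$ to $u'$. So $\Theta$ is injective.
\end{proof}

\begin{claim}\label{cla-fibseq}
There is a fibration sequence $\cN\to\prod_i\Omega^{p_i-1}\sX_i\to\Omega^{m-3}\sZ$. The base point of $\cN$ maps to the trivial component. On homotopy groups in positive degrees the second map is $\sum\pm w_i$.
\end{claim}

\begin{proof}
Remove from the complement of the trivial link an open ball with the base point on its boundary. This leaves the system $\cT'$ of a trivial link in $D^{m-2}$. Extending a morphism from $\cT'$ to $\cT$ means extending the map to $\sZ$ over the ball. So $\cN$ is the fibre of the restriction $\Map_*(\cT',\cU)\to\Omega^{m-3}\sZ$.

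The disc is a boundary connected sum of discs containing one component each. Thus $\cT'$ is a wedge of systems $\cT_i$, and the restriction is the loop product of the $r$ restrictions. In $\cT_i$ the space $X_i$ is a disc and $P_i=S^{p_i-2}$, while $X_j=Z$ and $P_j=*$ for $j\ne i$.

Let $\mathcal C_i$ be the system in which $P_i=S^{p_i-2}$ and all other spaces are points. The morphism $\mathcal C_i\to\cT_i$ is elementary of type $i$. A pointed morphism $\mathcal C_i\to\cU$ is a pointed homotopy between two constant maps $S^{p_i-2}\to\sX_i$, that is, a pointed map $x\colon S^{p_i-2}\to\Omega\sX_i$. By Lemma~\ref{lem-sat}(a),
\[ \Map_*(\cT_i,\cU)\simeq\Omega^{p_i-1}\sX_i. \]

The morphism $\cT_i\to\cU$ corresponding to $x$ is constant on $X_i$. It therefore maps $Z$ into the fibre of~\eqref{eq-fib}. Its restriction to the boundary sphere is, up to sign, adjoint to the pushed forward Thom class
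\[
D^{m-2}/S^{m-3}\to Q\bigl(S^{q_i+1}\wedge(\Omega\sX_i)_+\bigr).
\]
By duality this class is the image under $x$ of the cycle $[S^{p_i-2}]$, with its bounding framing. That image is the stabilization of $x$. So the restriction induces $\pm w_i$.

For the base point of $\cN$, the element of $\Omega^{p_i-1}\sX_i$ is represented by the union of $e_i$ and a standard disc in $S^{m-2}$ with the same boundary. This sphere bounds a ball which misses the other components, so it is null-homotopic in $\sX_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-seq}]
(a) Take the homotopy exact sequence of Claim~\ref{cla-fibseq} around $\pi_1\cN$ and apply Claim~\ref{cla-pi1}. The signs are absorbed by automorphisms of the summands.

(b) Put a link map in general position. On each component choose a point near which the link map is an embedding with no other sheets, and join these points by a tree which otherwise misses the link map. A regular neighbourhood of the tree is a ball meeting the components in standard discs. Its complement contains a string link map with the given closure.

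A concordance from a string link map to the trivial one is the same as an extension of its closure to a link map of discs in $D^{m+1}$. A null-homotopic link map has such an extension. Conversely, given an extension, remove from $D^{m+1}$ a ball chosen as above. This gives a link concordance to the trivial link, and hence a link homotopy by \cite[Theorem~1.1.1]{BPT}.

If $r=2$, or if all $p_i\le m-3$, then connected sum is well defined on $LM^m_{p_1,\dots,p_r}$; see \cite[2.3]{Kos88} and \cite[Corollary~1.2]{Mel}. Closure takes stacking to connected sum. It is then a surjective homomorphism from a group, with trivial kernel.
\end{proof}

\section{Applications and related problems}\label{sec-further}

\subsection{Two geometric criteria}

The following consequences can be stated without systems. The first says that disjointness passes through degree one normal maps, whatever their surgery obstructions. Here $\rho\colon V\to P$ is \emph{normal} if $TV$ is stably the pullback of a bundle $\eta$ over $P$.

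\begin{corollary}
Let $M$ and $P_i$ be as in Theorem~\ref{thm-main}. Let $v\colon\sqcup V_i\to M$ be a link map of closed manifolds, and let $\rho_i\colon V_i\to P_i$ be normal maps of degree one. Suppose that, for every $i$, there is a map $g_i\colon P_i\to M-\bigcup_{j\ne i}v(V_j)$ such that $g_i\rho_i$ is homotopic to $v|_{V_i}$ in this complement. Then the maps $g_i$ can be pulled apart in $M$.
\end{corollary}

\begin{proof}
Choose the decomposition for $v$ so thin that $g_i$ and the homotopy lie in $X_i$. Replace the source $V_i$ of $\cS(v)$ by $P_i$, with $\nu_i=g_i^*TM-\eta_i$, and push the Thom class forward. Since $\rho_i$ has degree one, the result is a formal link map. Apply Theorem~\ref{thm-main}.
\end{proof}

The second should be compared with Teichner's theorem on boundary link maps \cite{Tei}, where the bounding manifolds lie in $S^m$ itself.

\begin{corollary}
Let $1\le p_i\le m-2$. A link map $\sqcup S^{p_i}\to S^m$ is null-homotopic if and only if it extends to a link map $\sqcup V_i\to D^{m+1}$, where the $V_i$ are compact stably framed manifolds with $\partial V_i=S^{p_i}$ and each $V_i$ is null-homotopic in the complement of the other components.
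\end{corollary}

\begin{proof}
For necessity take discs. For sufficiency, use the null-homotopies to replace the sources of the framed system of $\sqcup V_i$ by points. The saturation $\cV$ of the result has contractible sources and total space, and it receives a morphism from the boundary system. By Theorem~\ref{thm-fill} the link map bounds disjoint discs. Conclude as in the proof of Theorem~\ref{thm-seq}(b).
\end{proof}

\subsection{Open problems}

Like Haefliger's theorem, Theorem~\ref{thm-seq} reduces geometry to homotopy groups without computing them. We have not obtained an analogue in codimension $2$ of the rank formula of \cite{CFS}. Nor do our results bear on the finiteness question of \cite{CFS} for \emph{isotopy} classes of Brunnian links in codimension $2$.

\begin{problem}
Suppose that some $q_i$ equal $1$. Describe the groups $\pi_g(\sX_i)\otimes\mathbb Q$, $g\ge2$, as modules over $\pi_1\sX_i$. Is $w$ rationally onto in the degrees that occur in Theorem~\ref{thm-seq}, as it is for embedded links of codimension $>2$ \cite{CFS}?
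\end{problem}

\begin{problem}
Compute the groups of Theorem~\ref{thm-seq} for $S^3\sqcup S^3\to S^5$, the case following that of \cite{ST19}.
\end{problem}

\end{document}
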